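\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Markov convexity and Poincar\'e inequalities]{Markov convexity and the flatness of spaces with a Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Markov 2-convex doubling space with a $(1,2)$-Poincar\'e inequality is close to a finite dimensional normed space at almost all locations and scales. In particular, it has a normed tangent at almost every point, and its dimension is an integer if it is Ahlfors regular. Thus the failure of Markov 2-convexity, known for the Heisenberg group and for Laakso spaces, is shared by all non-Euclidean spaces of this kind. This extends Cheeger's nonembedding theorem from linear targets to all Markov 2-convex ones, such as Alexandrov spaces of nonnegative curvature.

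Both exponents are sharp. Whenever $p\ge2$ and $1/p+1/q<1$, we construct a Markov $p$-convex metric on the square that satisfies a $(1,q)$-Poincar\'e inequality and has no Euclidean tangent.
\end{abstract}

\maketitle

\section{Introduction}

One aim of the Ribe program is to turn local properties of Banach spaces into invariants of arbitrary metric spaces. For uniform convexity, the resulting invariant is due to Lee, Naor, and Peres \cite{LNP}. If $\{Z_t\}_{t\in\Z}$ is a Markov chain, write $\tilde Z_t(s)$ for a copy that agrees with it up to time $s$ and is conditionally independent of it afterwards. A metric space $X$ is \emph{Markov $p$-convex} with constant $\Pi$ if
\begin{align}
\sum_{k=0}^\infty\sum_{t\in\Z}\frac{\E\, d\big(f(Z_t),f(\tilde Z_t(t-2^k))\big)^p}{2^{kp}}\le \Pi^p\sum_{t\in\Z}\E\, d\big(f(Z_t),f(Z_{t-1})\big)^p \label{markov}
\end{align}
for all Markov chains and all maps $f$ from their state spaces to $X$. This property is biLipschitz invariant. A Banach space has it exactly when it admits an equivalent $p$-convex norm \cite{LNP,MN}.

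Li \cite{li} proved that the Heisenberg group is Markov 4-convex and is not Markov $p$-convex for $p<4$. As Hilbert space is Markov 2-convex, this accounts for the Pansu--Semmes nonembedding theorem by a metric inequality. Gartland \cite{gartland} obtained estimates of this type for other Carnot groups. Laakso spaces, and more generally spaces with a thick family of geodesics, are not Markov convex for any exponent \cite{MN,ostrovskii}. In all of these results the Markov chain is built from a structure that is given in advance: a group law or a family of branching geodesics.

The Pansu--Semmes theorem is also a special case of a much more general one. Carnot groups and Laakso spaces are \emph{$q$-PI spaces}: they are doubling and satisfy a $(1,q)$-Poincar\'e inequality (see Section \ref{prelim}). Cheeger \cite{cheeger} showed that a PI space can embed biLipschitzly in $\R^N$ only if it is infinitesimally Euclidean, and Cheeger and Kleiner \cite{CK} extended this to Banach targets with the Radon--Nikod\'ym property. Their proofs differentiate the embedding, and so they need a linear target. It is natural to ask whether Markov convexity alone forces this rigidity. We show that it does, and we determine the Poincar\'e exponents for which it does.

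For a ball in $X$, let
\begin{align*}
\alpha(x,r)=r^{-1}\inf_V d_{GH}\big(\overline B(x,r),\overline B_V(0,r)\big),
\end{align*}
where $V$ runs over finite dimensional normed spaces and $d_{GH}$ is the pointed Gromov--Hausdorff distance.

\begin{theorem}\label{main}
Let $(X,d,\mu)$ be a 2-PI space that is Markov 2-convex. For each $\epsilon>0$ there is $K_0$, depending only on $\epsilon$ and on the PI and Markov convexity constants, such that
\begin{align*}
\frac1K\sum_{k=1}^K\frac1{\mu(B)}\int_B\alpha(x,2^{-k}R)\,d\mu(x)\le\epsilon
\end{align*}
for all $K\ge K_0$ and all balls $B$ of radius $R\le\diam X$.
\end{theorem}

It is enough to have Markov convexity on a set of positive measure.

\begin{corollary}\label{tangents}
Let $X$ be a 2-PI space and let $E\subset X$ be a Markov 2-convex Borel set. At almost every point of $E$, some tangent of $X$ is isometric to a normed space. If $X$ is Ahlfors $Q$-regular and $\mu(E)>0$, then $Q$ is an integer.
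\end{corollary}

\begin{corollary}\label{nonembed}
Let $X$ be a 2-PI space such that, at almost every point, no tangent is a normed space. Then no subset of positive measure embeds biLipschitzly into a Markov 2-convex metric space. In particular, no such subset embeds into an Alexandrov space of nonnegative curvature of any dimension, into the Wasserstein space $\mathcal P_2(\R^N)$, or into a Lipschitz quotient of a subset of Hilbert space.
\end{corollary}

Corollary \ref{nonembed} applies to all nonabelian Carnot groups and to all Ahlfors regular 2-PI spaces of non-integer dimension, for instance to every Loewner space of dimension $1<Q<2$. Nonembeddability into Alexandrov spaces was proved for Carnot groups by Pauls \cite{pauls}, and certain inverse limit spaces were treated by Cheeger, Kleiner, and Schioppa \cite{CKS}. The conclusion of Corollary \ref{tangents} is a normed version of the one that Gigli, Mondino, and Rajala \cite{GMR} derived from a Riemannian Ricci curvature bound. Here the hypotheses are biLipschitz invariant, and no splitting theorem is available.

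Cheeger's theorem holds for every Poincar\'e exponent, so one might expect the same of Theorem \ref{main}. This is false, and neither of the two exponents can be increased.

\begin{theorem}\label{sharp}
Let $2\le p<\infty$ and $1<q<\infty$ satisfy $1/p+1/q<1$. There is a metric on $[0,1]^2$ which, with Lebesgue measure, is $q$-PI and Markov $p$-convex, and which has no tangent biLipschitz equivalent to a Euclidean space.
\end{theorem}

Hence Markov 2-convex $q$-PI spaces must have Euclidean tangents if and only if $q\le2$. Likewise, Markov $p$-convex 2-PI spaces, $p\ge2$, must have Euclidean tangents if and only if $p=2$. By \cite{CK}, the spaces of Theorem \ref{sharp} embed in no Banach space with the Radon--Nikod\'ym property, even though they can be Markov 2-convex. Other PI spaces in which all differentiation takes place along one family of lines were built in \cite{laakso,KS}. Those spaces rely on branching geodesics, which we have to avoid.

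Two questions remain. We prove flatness at almost all scales, and we do not know whether a Markov 2-convex 2-PI space must be rectifiable. We also do not know, for $2<p<4$ and $1/p+1/q\ge1$, whether Markov $p$-convex $q$-PI spaces must have Euclidean tangents.

We now outline the proof of Theorem \ref{main}. An averaging over scales, in the manner of Furstenberg \cite{furstenberg}, reduces it to spaces that are their own tangents. On such a space we define a new metric by minimizing energy minus branching over random paths. This is modeled on Pisier's renorming \cite{pisier} and its version in \cite{MN}. Differentiating the new metric turns \eqref{markov} into a quadratic estimate for a single fork, which replaces the explicit Laakso graphs of \cite{li}. The estimate shows that straight lines do not branch, so they form measure preserving flows. A Hamilton--Jacobi argument then bounds the derivatives of these flows in $L^2$, and this is where the exponent of the Poincar\'e inequality enters. Finally, the flows are Lipschitz and commute, which forces the space to be a single copy of $\R^n$.

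\subsection{Preliminaries}\label{prelim}
Write $\LIP f$ for the Lipschitz constant of $f$, and $\Lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$. Write $f_A$ for the mean of $f$ over $A$. A \emph{$q$-PI space} is a complete geodesic space with more than one point, carrying a doubling measure, such that for some $C,\lambda\ge1$
\begin{align}
\big(|f-f_B|\big)_B\le Cr\,\big((\Lip f)^q\big)_{\lambda B}^{1/q} \label{PI}
\end{align}
for all Lipschitz $f$ and all balls $B$ of radius $r$. By \cite{keith} this agrees with the definition of Heinonen and Koskela \cite{HK}. A complete doubling space satisfying \eqref{PI} is quasiconvex, so it becomes geodesic after a biLipschitz change of metric.

Pointed spaces $(Y,d,\nu,y)$ are normalized by $\int(1-d(y,\cdot))_+\,d\nu=1$. Those with a given doubling constant form a compact metrizable space under pointed measured Gromov--Hausdorff convergence \cite{GMR}. A \emph{tangent} at $y$ is a limit of the spaces $(Y,d/r_j,\nu_j,y)$ with $r_j\to0$, where $\nu_j$ is the normalized multiple of $\nu$. A nontrivial limit of uniformly $q$-PI spaces is $q$-PI, with constants depending only on the given ones \cite{cheeger,keith}. As a hypothesis, we use \eqref{markov} only for chains with finitely many values that are constant outside a bounded time interval. In this form it passes to limits with the same constant.

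A \emph{chart} of dimension $n$ is a set $U$ of positive measure and a Lipschitz map $\phi:Y\to\R^n$ such that, for every Lipschitz $f$ and almost every $y\in U$, there is a unique $\nabla f(y)\in\R^n$ with
\begin{align}
f(y')=f(y)+\nabla f(y)\cdot(\phi(y')-\phi(y))+o(d(y,y')). \label{diff}
\end{align}
By \cite{cheeger}, a PI space is covered, up to a null set, by countably many charts of bounded dimension.

Let $\phi:Y\to(\R^n,\|\cdot\|)$ be 1-Lipschitz. A \emph{$v$-line} is a $\|v\|$-Lipschitz curve $\ell:\R\to Y$ with $\phi(\ell_t)=\phi(\ell_0)+tv$. A \emph{line system} of dimension $n$ consists of such a $\phi$ and, for each $v\in\R^n$, a measure $P_v$ on the $v$-lines that is invariant under time shifts and has image $\nu$ under $\ell\mapsto\ell_0$.

\begin{theorem}[{\cite[Introduction and Section 7]{CKS}}]\label{cks}
At almost every point of an $n$-dimensional chart of a PI space, every tangent carries a line system of dimension $n$.
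\end{theorem}

In \cite{CKS}, the measure of the tangent is written as an integral of arclength measures on $v$-lines. One obtains $P_v$ by integrating over all time shifts of these lines.

Since $Y$ is proper and $\nu$ has full support, every point lies on a line in the support of $P_v$. Suppose that all charts of $Y$ have dimension at most $n$. Then $(Y,\phi)$ is itself a chart. Indeed, the lines show that the differential of $\phi$ with respect to any chart is onto $\R^n$, hence invertible. We then call the line system \emph{complete}. In this case $\Lip f=\|\nabla f\|_*$ wherever \eqref{diff} holds.

\section{Flatness of Markov 2-convex spaces}

Call $y\in Y$ \emph{recurrent} if $(Y,d,\nu,y)$ is a tangent of $Y$ at $y$. Theorem \ref{main} will follow from this rigidity statement.

\begin{proposition}\label{rigid}
Let $Y$ be a Markov 2-convex 2-PI space in which almost every point is recurrent. Then $Y$ is isometric to a finite dimensional normed space.
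\end{proposition}

Fix such a $Y$, and let $n$ be the largest dimension of a chart. By \eqref{PI}, $n\ge1$. Applying Theorem \ref{cks} at a recurrent point of an $n$-dimensional chart, we see that $Y$ itself has a complete line system $(\phi,\{P_v\})$.

\subsection{A new metric}
A \emph{strategy} on $[a,b]$ is a $Y$-valued process $Z$ with Lipschitz paths, defined on a finite probability space and adapted to a filtration $(\cF_t)$ with $\cF_a$ trivial. Let $\tilde Z(s)$ be a conditionally independent copy given $\cF_s$, and put
\begin{align*}
V(s,t)=\E\, d(Z_t,\tilde Z_t(s))^2,\qquad \Gamma(Z)=\iint_{a<s<t<b}\frac{V(s,t)}{(t-s)^3}\,ds\,dt.
\end{align*}

\begin{lemma}\label{gain}
$\Gamma(Z)\le6\Pi^2\,\E\int_a^b|Z'|^2$, where $|Z'|$ is the metric speed.
\end{lemma}

\begin{proof}
Extend $Z$ and its filtration constantly outside $[a,b]$. If $s\le s'$, then $V(s',t)\le4V(s,t)$, as we see by comparing both $Z$ and $\tilde Z(s')$ with a third copy that is conditionally independent of them given $\cF_s$. Hence
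\begin{align*}
\Gamma(Z)\le6\sum_{k\in\Z}4^{-k}\int_\R V(t-2^k,t)\,dt.
\end{align*}
Let $h=2^{-m}$. The atoms of $\cF_{\tau+ih}$, $i\in\Z$, form a Markov chain. By \eqref{markov} and Cauchy--Schwarz,
\begin{align*}
\sum_{k\ge0}4^{-k}\sum_iV\big(\tau+(i-2^k)h,\tau+ih\big)\le\Pi^2h\,\E\int|Z'|^2.
\end{align*}
Integrate over $\tau\in[0,h]$, divide by $h^2$, and let $m\to\infty$.
\end{proof}

Let $\Lambda=6\Pi^2+1$ and define the \emph{cost} $A(Z)=\Lambda\,\E\int|Z'|^2-\Gamma(Z)$. Then
\begin{align}
\E\int|Z'|^2\le A(Z)\le\Lambda\,\E\int|Z'|^2. \label{cost}
\end{align}
Stretching time by a factor $T$ divides the cost by $T$. If strategies are run one after another, each chosen according to the past, then the total cost equals the sum of the expected costs minus the part of $\Gamma$ coming from times $s,t$ in different pieces. In particular, the cost is subadditive.

Let $\rho(y,z)^2$ be the infimal cost of a strategy on $[0,1]$ that starts at $y$ and surely ends at $z$. By \eqref{cost}, $d\le\rho\le\sqrt\Lambda\,d$. Concatenating and optimizing the division of time gives
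\begin{align}
\rho(y,z)\le A(Z)^{1/2}+\big(\E\,\rho(Z_1,z)^2\big)^{1/2} \label{triangle}
\end{align}
for every strategy $Z$ on $[0,1]$ starting at $y$. So $\rho$ satisfies the triangle inequality, though it need not be symmetric.

Next we measure what strategies with a free endpoint can achieve on small scales. For $\xi\in\R^n$ let
\begin{align*}
h_r(y,\xi)=\sup\Big\{r^{-1}\,\xi\cdot\E\big(\phi(Z_1)-\phi(y)\big): Z\text{ on }[0,1],\ Z_0=y,\ A(Z)<r^2\Big\},
\end{align*}
and $H_y(\xi)=\limsup_{r\to0}h_r(y,\xi)$. A strategy can be preceded by a short geodesic at small cost, so $h_r$ is lower semicontinuous in $y$, and $H_y$ is Borel in $y$. The function $H_y$ is sublinear. By \eqref{cost} and the existence of lines through $y$, it lies between $\Lambda^{-1/2}\|\xi\|_*$ and $\|\xi\|_*$. Let
\begin{align*}
N_y(v)=\sup\{\xi\cdot v:H_y(\xi)\le1\}
\end{align*}
be the dual gauge. The next lemma says that typical lines can be followed at this optimal rate.

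\begin{lemma}\label{follow}
For $P_v$-almost every $\ell$ and all $s<t$,
\begin{align*}
\rho(\ell_s,\ell_t)\le\int_s^tN_{\ell_u}(v)\,du,\qquad \rho(\ell_t,\ell_s)\le\int_s^tN_{\ell_u}(-v)\,du.
\end{align*}
\end{lemma}

\begin{proof}
Let $f=\rho(\cdot,z)$, and let $y\ne z$ be a point where \eqref{diff} holds. For each $\epsilon>0$, the remainder in \eqref{diff} is at most $\epsilon\, d(y,y')+C_\epsilon\, d(y,y')^2$ for all $y'$. If $Z_0=y$ and $A(Z)<r^2$, then $\E\, d(y,Z_1)^2\le r^2$. Thus, uniformly over such $Z$,
\begin{align*}
\big(\E f(Z_1)^2\big)^{1/2}=\E f(Z_1)+O(r^2)=f(y)+\nabla f(y)\cdot\E\big(\phi(Z_1)-\phi(y)\big)+o(r).
\end{align*}
By \eqref{triangle}, $H_y(-\nabla f(y))\le1$. Hence $-\nabla f(y)\cdot w\le N_y(w)$ for all $w$.

Let $z$ run over a countable dense set. For $P_v$-almost every $\ell$ and almost every $u$, the point $\ell_u$ is as above for all these $z$. Integrating gives $\rho(\ell_s,z)-\rho(\ell_t,z)\le\int_s^tN_{\ell_u}(v)\,du$, and we let $z\to\ell_t$. The second inequality follows by reversing time.
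\end{proof}

\subsection{The fork inequality}
Suppose that we are given a possibly asymmetric metric $\rho$ comparable to $d$ and a possibly asymmetric norm $N$ on $\R^n$. Put $L=N^2$, and choose a subgradient $\xi_v$ of $L$ at each $v$. Call a $v$-line \emph{calibrated} if $\rho(\ell_s,\ell_t)\le N((t-s)v)$ for all $s,t\in\R$. For a Lipschitz curve $\gamma$ on an interval $[a,b]$ of length $T$, define its energy and its \emph{excess}
\begin{align*}
\cE(\gamma)&=\sup_{a=t_0<\dots<t_J=b}\ \sum_i\frac{\rho(\gamma_{t_{i-1}},\gamma_{t_i})^2}{t_i-t_{i-1}},\\
e_v(\gamma)&=\cE(\gamma)-TL(v)-\xi_v\cdot\big(\phi(\gamma_b)-\phi(\gamma_a)-Tv\big).
\end{align*}
Both are additive under concatenation. If $\gamma$ is a segment of a calibrated $w$-line, then
\begin{align}
e_v(\gamma)\le T\big(L(w)-L(v)-\xi_v\cdot(w-v)\big). \label{line-excess}
\end{align}

\begin{proposition}\label{fork}
There are a complete line system on $Y$, a function $\rho$ with $d\le\rho\le\sqrt\Lambda\,d$ satisfying the triangle inequality, and an asymmetric norm $N$, such that all lines in the support of each $P_v$ are calibrated and the following holds. If $\ell$ is a calibrated $v$-line and $\gamma:[0,T]\to Y$ is Lipschitz with $\gamma_0=\ell_0$, then
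\begin{align}
\int_0^Td(\gamma_t,\ell_t)^2\,dt\le8T^2e_v(\gamma). \label{fork-ineq}
\end{align}
\end{proposition}

\begin{proof}
By the theorems of Lusin and Egorov, there is a compact set $E$ of positive measure on which $y\mapsto H_y$ is continuous and $\sup_{r<\delta}h_r(y,\xi)\to H_y(\xi)$ as $\delta\to0$, uniformly in $y\in E$ and $|\xi|\le1$. Let $y_0\in E$ be a recurrent density point, and put $N=N_{y_0}$. Then, for strategies on $[0,1]$ that start in $E$,
\begin{align}
L\big(\E(\phi(Z_1)-\phi(Z_0))\big)\le(1+o(1))A(Z)\qquad\text{as }Z_0\to y_0,\ A(Z)\to0. \label{lower}
\end{align}

Choose $r_j\to0$ so that $Y_j=(Y,d/r_j,\nu_j,y_0)$ converges to a space $Y_\infty$ isomorphic to $Y$. After passing to a subsequence, $\phi_j=(\phi-\phi(y_0))/r_j$ and $\rho_j=\rho/r_j$ converge too. We construct the required objects on $Y_\infty$ from these limits.

Fix $v$. Reparametrize lines by $t\mapsto\ell_{r_jt}$, and rescale $P_v$ by the same factor as $\nu$. This gives shift invariant measures $P_v^j$ on the $v$-lines of $Y_j$, with marginals $\nu_j$. By Arzel\`a--Ascoli they subconverge vaguely to a shift invariant measure on the $v$-lines of $Y_\infty$, with marginal $\nu_\infty$. The resulting line system is complete, since $Y_\infty\cong Y$. By Lemma \ref{follow}, the integral of $\big(\rho_j(\ell_s,\ell_t)-N((t-s)v)\big)_+$ with respect to $P_v^j$, over the lines starting in a fixed ball, is at most
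\begin{align*}
|t-s|\int_{B}\max_\pm|N_y(\pm v)-N(\pm v)|\,d\nu_j(y),
\end{align*}
where $B\subset Y_j$ is a larger ball about $y_0$ of fixed radius. This tends to 0 by the choice of $y_0$. So the lines in the support of the limit are calibrated.

To prove \eqref{fork-ineq}, rescale time so that $T=1$, and put $w=\phi(\gamma_1)-\phi(\gamma_0)$. Fix a large integer $J$. Approximate the points $\ell_{i/J}$, $|i|\le J$, and $\gamma_{i/J}$, $1\le i\le J$, by points of $Y_j$. Since $y_0$ is a density point, the approximation of $\ell_{-1}$ can be taken in $E$. Define a strategy $Z$ in $Y_j$ on $[-1,1]$ as follows. It visits the approximations of the $\ell_{i/J}$ up to time 0. It then tosses a fair coin to decide whether to go on along $\ell$ or along $\gamma$. Consecutive points are joined in time $1/J$ by strategies of almost minimal cost.

Below, $o(1)$ tends to 0 as $j\to\infty$ and then $J\to\infty$. The expected costs of the pieces add up to at most $L(v)+\frac12(L(v)+\cE(\gamma))+o(1)$. By \eqref{cost}, each piece stays within $O(1/J)$ of its endpoints in $L^2$. If $s<0<t$, then $Z$ and $\tilde Z(s)$ toss different coins with probability $\frac12$, so $V(s,t)\ge\frac12d(\gamma_t,\ell_t)^2-o(1)$. Also $(t-s)^{-3}\ge\frac18$. Therefore
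\begin{align*}
A(Z)\le\tfrac32L(v)+\tfrac12\cE(\gamma)-\tfrac1{16}\int_0^1d(\gamma_t,\ell_t)^2\,dt+o(1).
\end{align*}
The mean increment of $\phi_j$ along $Z$ tends to $2v+\frac12(w-v)$. So \eqref{lower}, rescaled, and convexity give
\begin{align*}
A(Z)\ge2L\big(v+\tfrac14(w-v)\big)-o(1)\ge2L(v)+\tfrac12\xi_v\cdot(w-v)-o(1).
\end{align*}
These two inequalities yield \eqref{fork-ineq}.
\end{proof}

\subsection{The flows}
From now on we use the objects given by Proposition \ref{fork}. By \eqref{line-excess} and \eqref{fork-ineq}, applied to $v$ and to $-v$, there is exactly one calibrated $v$-line $\ell$ with a given $\ell_0=y$. Put $\Phi_v(y)=\ell_1$. Uniqueness implies that $\ell_t=\Phi_{tv}(y)$, that $t\mapsto\Phi_{tv}$ is a flow, and, by compactness, that $\Phi_v(y)$ is continuous in $(v,y)$. Shift invariance of $P_v$ implies that $\Phi_v$ preserves $\nu$.

By Alexandrov's theorem, the convex function $L$ is twice differentiable almost everywhere. It also has quadratic growth. So for almost every $v$ there is $C_v$ such that
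\begin{align}
L(w)-L(v)-\xi_v\cdot(w-v)\le C_v|w-v|^2\qquad\text{for all }w\in\R^n. \label{good}
\end{align}
Call $v\neq0$ \emph{good} if such a bound holds at both $v$ and $-v$. Nonzero multiples of good vectors are good. In this subsection, $f$, $g$, and $\zeta$ are Lipschitz functions with compact support.

\begin{lemma}\label{weak}
If $v$ is good and $t\in[0,1]$, then
\begin{align}
\int\big((\nabla f)\circ\Phi_{tv}\big)\,g\,d\nu=-\int(f\circ\Phi_{tv})\,\nabla g\,d\nu. \label{weak-eq}
\end{align}
In particular, $\int g\nabla f\,d\nu=-\int f\nabla g\,d\nu$.
\end{lemma}

\begin{proof}
Fix $w\in\R^n$, and let $D_\epsilon(t,y)=d(\Phi_{t(v+\epsilon w)}y,\Phi_{tv}y)$. Then $D_\epsilon\to0$ pointwise. By \eqref{line-excess}, \eqref{fork-ineq}, and \eqref{good}, we have $\int_0^1D_\epsilon^2\,dt\le C\epsilon^2$ for every $y$. As the flow preserves $\nu$, \eqref{diff} holds at $\Phi_{tv}y$ for almost every $(t,y)$. Thus
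\begin{align*}
f(\Phi_{t(v+\epsilon w)}y)-f(\Phi_{tv}y)=\epsilon t\,w\cdot\nabla f(\Phi_{tv}y)+\eta_\epsilon(t,y)D_\epsilon(t,y),
\end{align*}
where $\eta_\epsilon$ is bounded and tends to 0 almost everywhere. By Cauchy--Schwarz, the last term is $o(\epsilon)$ in $L^1(dt\,d\nu)$ on bounded sets. The same holds for $g$ and $-v$. We may therefore differentiate
\begin{align*}
\int(f\circ\Phi_{t(v+\epsilon w)})\,g\,d\nu=\int f\,(g\circ\Phi_{-t(v+\epsilon w)})\,d\nu
\end{align*}
at $\epsilon=0$, in $L^1(dt)$. After a change of variables on the right, this gives \eqref{weak-eq} for almost every $t$. Both sides are continuous in $t$, as we see by writing the left side as $\int\nabla f\,(g\circ\Phi_{-tv})\,d\nu$.
\end{proof}

So $f\circ\Phi_{tv}$ has a bounded gradient in a weak sense. This is not yet enough, because \eqref{PI} applies only to limits of Lipschitz functions. The next proof constructs the approximations.

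\begin{lemma}\label{lipschitz}
If $v$ is good, then $\Phi_v$ is Lipschitz, with a constant that depends only on the PI constants. Moreover, $\nabla(f\circ\Phi_v)=(\nabla f)\circ\Phi_v$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\eta$ and $\chi$ be smooth probability densities supported in $(0,\frac14)$ and $(\frac12,1)$, respectively. For $s\in[0,\frac12]$ and $0<\epsilon\le1$, put
\begin{align*}
u_\epsilon(y,s)&=\sup\Big\{\int_s^1\chi(t)f(\gamma_t)\,dt-\frac{e_v(\gamma)}\epsilon:\ \gamma:[s,1]\to Y\text{ Lipschitz},\ \gamma_s=y\Big\},\\
u_0(y,s)&=\int_s^1\chi(t)f(\Phi_{(t-s)v}y)\,dt.
\end{align*}
By \eqref{fork-ineq}, the integral for $\gamma$ exceeds $u_0(y,s)$ by at most $Ce_v(\gamma)^{1/2}$. Hence
\begin{align}
u_0\le u_\epsilon\le u_0+C\epsilon. \label{close}
\end{align}
Only curves of bounded excess matter in the supremum. These have bounded energy, since $\|\phi(\gamma_1)-\phi(\gamma_s)\|^2\le\cE(\gamma)$. Suppose that we precede such a curve by a unit speed geodesic of small length $\delta$ and compress it affinely into the remaining time. Then both the integral and the excess change by $O(\delta)$. So $u_\epsilon$ is Lipschitz in $y$, uniformly in $s$, with a constant depending on $\epsilon$. The same reparametrization shows that it is continuous in $s$.

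For $0\le\epsilon\le1$, let
\begin{align*}
F_\epsilon=\int\eta(s)u_\epsilon(\cdot,s)\,ds,\qquad G_\epsilon=\int\eta'(s)u_\epsilon(\cdot,s)\,ds.
\end{align*}
A competitor may begin by following a calibrated $w$-line for a short time $h$. So, for $\epsilon>0$ and $s\le\frac14$, \eqref{line-excess} and \eqref{good} give
\begin{align*}
u_\epsilon(y,s)\ge u_\epsilon(\Phi_{hw}y,s+h)-hC_v|w-v|^2/\epsilon.
\end{align*}
Integrate against $\eta(s)$, divide by $h$, and let $h\to0$. Wherever $F_\epsilon$ is differentiable, we get $w\cdot\nabla F_\epsilon-C_v|w-v|^2/\epsilon\le G_\epsilon$ for all $w$. The best choice of $w$ gives
\begin{align}
v\cdot\nabla F_\epsilon+\frac{\epsilon}{4C_v}|\nabla F_\epsilon|^2\le G_\epsilon\quad\text{a.e.} \label{HJ}
\end{align}
On the other hand, $u_0(\Phi_{hv}y,s+h)=u_0(y,s)$. Thus $G_0$ is the derivative of $F_0$ along the flow $\Phi_{tv}$. Since the flow preserves $\nu$, we get $\int\zeta G_0\,d\nu=-\int F_0\,v\cdot\nabla\zeta\,d\nu$. Multiply \eqref{HJ} by $\zeta\ge0$, integrate by parts using Lemma \ref{weak}, and subtract this identity. By \eqref{close},
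\begin{align*}
\frac\epsilon{4C_v}\int\zeta|\nabla F_\epsilon|^2\,d\nu\le\int\zeta(G_\epsilon-G_0)\,d\nu+\int(F_\epsilon-F_0)\,v\cdot\nabla\zeta\,d\nu=O(\epsilon).
\end{align*}
So $\nabla F_\epsilon$ is bounded in $L^2_{\rm loc}$, while $F_\epsilon\to F_0$ uniformly.

We have $F_0=\int\kappa(\tau)\,f\circ\Phi_{\tau v}\,d\tau$, where $\kappa(\tau)=\int\eta(s)\chi(s+\tau)\,ds$ is a probability density on $(0,1)$. By Lemma \ref{weak}, the weak limit of $\nabla F_\epsilon$ is $\int\kappa(\tau)(\nabla f)\circ\Phi_{\tau v}\,d\tau$, whose dual norm is at most $\LIP f$. By Mazur's lemma, convex combinations of the $\nabla F_\epsilon$ converge to it in $L^2(\lambda B)$, for any given ball $B$. Now \eqref{PI} with $q=2$ gives
\begin{align*}
\big(|F_0-(F_0)_B|\big)_B\le Cr\LIP f
\end{align*}
for every ball $B$ of radius $r$. As $F_0$ is continuous, telescoping over balls shows that $\LIP F_0\le C'\LIP f$, where $C'$ depends only on the PI constants.

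Let $\eta$ and $\chi$ concentrate at $\frac18$ and $\frac58$. Then $\LIP(f\circ\Phi_{v/2})\le C'\LIP f$. Taking $f$ to be a truncated distance function and replacing $v$ by $2v$ proves the first claim. The second now follows from Lemma \ref{weak}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Let $v$ and $w$ be good. In $L^2(\nu)$ we have $\frac d{dt}f\circ\Phi_{tw}=(w\cdot\nabla f)\circ\Phi_{tw}$. So Lemmas \ref{lipschitz} and \ref{weak} give
\begin{align*}
\frac d{dt}\int(f\circ\Phi_{tw}\circ\Phi_v)(g\circ\Phi_{tw})\,d\nu=\int w\cdot\nabla\big[(f\circ\Phi_{tw}\circ\Phi_v)(g\circ\Phi_{tw})\big]\,d\nu=0.
\end{align*}
Hence $\Phi_{tw}\Phi_v\Phi_{-tw}=\Phi_v$. Choose a basis $v_1,\dots,v_n$ of good vectors. Then $\Psi_t=\Phi_{t_1v_1}\cdots\Phi_{t_nv_n}$ is a continuous action of $\R^n$ by uniformly Lipschitz maps, and $\phi(\Psi_ty)=\phi(y)+\sum_it_iv_i$.

Fix $y_1\in Y$. The function $\inf_td(\Psi_ty,y_1)$ is Lipschitz in $y$ and invariant under the action. So its gradient vanishes, and by \eqref{PI} it is identically 0. The formula for $\phi(\Psi_ty)$ shows that the infimum is attained. Thus $Y$ is a single orbit, and $\phi$ is a bijection. Any two points are then joined by a $v$-line, so $\phi$ is an isometry onto $(\R^n,\|\cdot\|)$.
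\end{proof}

\subsection{Averaging over scales}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem fails for some $\epsilon$, along spaces $X_i$ with fixed constants, balls $B_i$ of radius $R_i$, and integers $K_i\to\infty$. Let $\cK$ be the closure of the set of all normalized pointed spaces $(X_i,d/r,\mu,x)$ with $r\le\diam X_i$. It is compact and consists of Markov 2-convex 2-PI spaces. The map $S:\cK\to\cK$ that doubles all distances is continuous. So is the function $\alpha(y,1)$ of a pointed space, because the spaces are geodesic.

Choose $x\in B_i$ according to normalized measure and $k\in\{1,\dots,K_i\}$ uniformly. Let $\mathbf P_i$ be the law of $(X_i,2^kd/R_i,\mu,x)$. Define $\mathbf P_i'$ in the same way, but with $x\in2B_i$. Along a subsequence, these converge to $S$-invariant probability measures $\mathbf P$ and $\mathbf P'$, and $\int\alpha\,d\mathbf P\ge\epsilon$. By the Poincar\'e recurrence theorem, the base point is $\mathbf P'$-almost surely recurrent.

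For an integer $a\ge1$, let $R_a$ be the Markov kernel on $\cK$ that moves the base point $y$ to a random point, with density proportional to $(a-d(y,\cdot))_+$. It preserves continuous functions. For the scales with $a2^{-k}\le1$, the new base point lies in $2B_i$, and by doubling its law is at most a constant times the normalized measure there. The remaining scales have probability tending to 0. Hence $\mathbf PR_a\le C\mathbf P'$.

It follows that, for $\mathbf P$-almost every space, almost every point is recurrent. By Proposition \ref{rigid} such a space is normed. So $\alpha=0$ $\mathbf P$-almost surely, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tangents}]
At almost every $x$, every tangent at any point of a tangent of $X$ at $x$ is again a tangent of $X$ at $x$ (\cite{ledonne}, \cite[Theorem 3.2]{GMR}). Take such an $x$ that is also a density point of $E$. A tangent $Y$ at $x$ is a 2-PI space and a limit of rescalings of $E$, so Theorem \ref{main} applies to it. By Fatou's lemma, $\liminf_{r\to0}\alpha(y,r)=0$ for some $y\in Y$. The dimensions of the approximating normed spaces are bounded, by doubling. So $Y$ has a tangent whose unit ball is that of a normed space $V$. One more blow-up gives $V$ itself. Finally, tangents of an Ahlfors $Q$-regular space are Ahlfors $Q$-regular, so in that case $Q=\dim V$.
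\end{proof}

\begin{proof}[Proof of Corollary \ref{nonembed}]
The first assertion follows from Corollary \ref{tangents}, applied to the closure of the subset. For the second, we recall why the listed spaces are Markov 2-convex (see also \cite{ANN}). In nonnegative curvature, $\E\, d(U,U')^2\le2\,\E\, d(U,y)^2$ for every point $y$ and all i.i.d.\ finitely valued $U,U'$ \cite{sturm}. If $U$ takes the values $x,z,w$ with probabilities $\frac12,\frac14,\frac14$, this reads
\begin{align*}
\frac{d(x,z)^2+d(x,w)^2}2+\frac{d(z,w)^2}4\le2d(x,y)^2+d(y,z)^2+d(y,w)^2.
\end{align*}
Markov 2-convexity follows from this four point inequality by the argument of \cite[Section 2]{MN}. The space $\mathcal P_2(\R^N)$ has nonnegative curvature \cite{sturm2}, and Lipschitz quotients preserve Markov convexity \cite{MN}.
\end{proof}

\section{Sharpness of the exponents}

In this section we prove Theorem \ref{sharp}. In our space, a curve can move vertically only by zigzagging between two columns of gates, on all scales at once. The gates are large enough for a Poincar\'e inequality, and the zigzags are wasteful enough for Markov convexity.

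Let $q'=q/(q-1)$ and fix $\kappa$ with $q'<\kappa<p$. For a large integer $M$, choose integers $m\equiv1\pmod4$ and $T$ with
\begin{align*}
300M^{1/\kappa}\le m\le310M^{1/\kappa},\qquad300M\le mT\le400M.
\end{align*}
Define $\beta$ by $mT=M^\beta$. We take $M$ so large that
\begin{align}
4mM^{-1/q'}\le\tfrac12,\qquad\kappa\beta\le p. \label{params}
\end{align}
Put $r_k=M^{-k}$. Implicit constants may depend on these parameters.

\subsection{The space}
We use coordinates $(x,z)$. The unit square is the only \emph{cell} of level 0. A cell of level $k$ is a closed rectangle of width $r_k$. Cut it into $M$ equal columns and $m$ equal horizontal bands. The rectangle in column $i$ and band $j$ is \emph{tall} if
\begin{align*}
i=2\text{ and }j\not\equiv2\pmod4,\qquad\text{or}\qquad i=4\text{ and }j\not\equiv0\pmod4.
\end{align*}
Tall rectangles are cells of level $k+1$. Each other rectangle is cut into $T$ \emph{thin} cells of level $k+1$, of equal height.

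The first and last columns contain only thin cells, and the first and last bands have the same pattern. By induction, two cells of the same level that share a segment have heights in ratio $1$ or $T^{\pm1}$. If they lie side by side, their $z$-projections are nested.

A \emph{node} of level $k$ is a number $a\in r_k\Z\cap[0,1]$. Partition the $z$-axis by taking, at each height, the larger of the level $k$ cells that have a side on the line $x=a$. Let $\zeta_a(z)$ be the increasing piecewise linear function that gives each interval of this partition length 1. For $j\geq0$, each cell of level $k+j$ that lies in the strip $|x-a|\le r_k$ has $\zeta_a$-height at least $T^{-1}(mT)^{-j}$.

A \emph{path} is a finite concatenation of horizontal and vertical segments. Fix a level $K$. A vertical segment in a level $K$ cell of height $h$ is given length $r_K|\Delta z|/h$; on a common side of two cells we use the larger $h$. Let $V(\gamma)$ be the total length of the vertical segments of $\gamma$, and let $|\gamma|_K$ be $V(\gamma)$ plus the total variation of $x$. Let $d_K$ be the associated length metric.

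For $j\le K$, list the nodes of level $j$ that are visited by the $x$-coordinate of $\gamma$, omitting consecutive repetitions. This is a nearest neighbor walk. Let $n_j$ be its number of steps and $R_j(\gamma)$ its number of changes of direction. Put
\begin{align*}
\tau_j(\gamma)=r_jR_j(\gamma)\quad(j<K),\qquad\tau_K(\gamma)=r_KR_K(\gamma)+V(\gamma).
\end{align*}
The sum of $\tau_j$ over non-overlapping subpaths of $\gamma$ is at most $\tau_j(\gamma)$.

\begin{lemma}\label{turns}
$\sum_{j=0}^K\tau_j(\gamma)\le4|\gamma|_K$.
\end{lemma}

\begin{proof}
The word of steps at level $j$ is obtained from the word at level $j-1$ by repeating each letter $M$ times and inserting $n_j-Mn_{j-1}$ more letters. Each insertion adds at most two changes of direction. Hence
\begin{align*}
r_jR_j\le M^{-1}r_{j-1}R_{j-1}+2(r_jn_j-r_{j-1}n_{j-1}).
\end{align*}
Sum over $j$, using that $R_0\le n_0$ and that $r_Kn_K$ is at most the variation of $x$.
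\end{proof}

The following lemma bounds vertical progress in terms of changes of direction. Let $\omega(W)=\max\{W,W^{1/\kappa}\}$.

\begin{lemma}\label{climb}
Let $a$ be a node of level $k\le K$. Let $\gamma$ be a path along which $|x-a|<r_k$, except perhaps at the final time. Then the oscillation $\Psi$ of $\zeta_a$ along $\gamma$ satisfies $\Psi\le\omega(W)$ for a number $W=W(\gamma)$ with
\begin{align}
r_kW\le2M\sum_{j=k}^K2^{k-j}\tau_j(\gamma)\lesssim|\gamma|_K. \label{W}
\end{align}
\end{lemma}

\begin{proof}
If $k=K$, take $W=V(\gamma)/r_K$. Otherwise, cut $\gamma$ at the times when its level $k+1$ walk begins or makes a step. Each nontrivial piece $\gamma_i$ satisfies the hypothesis for a node $b_i$ of level $k+1$ with $|b_i-a|<r_k$. Here $b_i$ is the node at which the piece starts, or a suitable adjacent node for the initial piece. By downward induction, the oscillation $\Psi_i$ of $\zeta_{b_i}$ along $\gamma_i$ is at most $\omega(W_i)$. Put $R=R_{k+1}(\gamma)$ and
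\begin{align*}
W=R+\frac1{2M}\sum_iW_i.
\end{align*}
Unwinding this recursion and using Lemma \ref{turns} gives \eqref{W}.

Call $b_i$ \emph{special} if it is an endpoint of the second or fourth column of a level $k$ cell. There are at most 8 special nodes. The walk visits each node at most $R+1$ times. So there are at most $2M(R+2)$ pieces, and at most $8R+9$ of them are special.

Along a piece that is not special, $\zeta_a$ oscillates by at most $\Psi_i/(mT)$. In a second or fourth column, tall cells occur in runs of at most four, separated by $T$ thin cells. So the tall cells account for at most $\min\{\Psi_i,4\}+4\Psi_i/T$ of $\Psi_i$. A tall cell has $\zeta_a$-height at most $1/m$, and a thin one at most $1/(mT)$. Therefore
\begin{align*}
\Psi\le\frac1m\sum_{i\text{ special}}\min\{\Psi_i,4\}+\frac5{mT}\sum_i\Psi_i.
\end{align*}
We have $\min\{\Psi_i,4\}\le4W_i^{1/\kappa}\le8(MW)^{1/\kappa}$. So the first sum is at most $32R+72(MW)^{1/\kappa}\le104M^{1/\kappa}\omega(W)$. By H\"older's inequality, the second sum is at most
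\begin{align*}
2MW+\big(2M(W+2)\big)^{1-1/\kappa}(2MW)^{1/\kappa}\le8M\omega(W).
\end{align*}
Hence $\Psi\le\big(\frac{104}{300}+\frac{40}{300}\big)\omega(W)$.
\end{proof}

For $k\le K$, the metrics $d_K$ have the following properties, with constants independent of $k$ and $K$.
\begin{enumerate}
\item[(i)] Each cell of level $k$ has diameter at most $Cr_k$.
\item[(ii)] Two points at distance less than $cr_k$ lie in level $k$ cells that meet.
\end{enumerate}
For (i), suppose that every level $k+1$ cell can be crossed from bottom to top with length $c_{k+1}r_{k+1}$. Using one tall cell in each band, we cross a level $k$ cell with length $m(c_{k+1}+4)r_{k+1}$. As $m\le M/2$ and $c_K=1$, we may take $c_k=4$ for all $k$. From any point we reach the bottom of its level $k$ cell by crossing at most $mT$ cells of each finer level, and the total length is $O(r_k)$. For (ii), apply Lemma \ref{climb} with the node $a$ nearest to the first point. If $c$ is small, then $\Psi<1/T$, which is less than the $\zeta_a$-height of any level $k$ cell in the strip.

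By (i), a subsequence of the $d_K$ converges uniformly. The limit $d$ satisfies (i) and (ii) for all $k$, so it is a geodesic metric that induces the usual topology. We write $X=([0,1]^2,d)$. Horizontal segments have their Euclidean length, and $x$ is 1-Lipschitz. A cell has area comparable to that of its parent and of its neighbors. Hence (i) and (ii) also show that Lebesgue measure is doubling.

\subsection{The Poincar\'e inequality}

\begin{proposition}
$X$ is a $q$-PI space.
\end{proposition}

\begin{proof}
Let $f$ be Lipschitz. For a cell $P$ of level $k$, put $G(P)=r_k\big((\Lip f)^q\big)_P^{1/q}$. By integrating along horizontal segments, the mean of $f$ over any of the $M$ rectangles in a band of $P$ is within $CG(P)$ of its mean over that band.

Let $P'$ be the level $k$ cell directly above $P$. There is a chain of tall children from the bottom band of $P$ to the top band of $P'$ in which consecutive cells either lie in the same band or lie one directly above the other. We may choose it with $2m-1$ vertical steps $(A,A')$, each cell occurring in at most two of them. The means $f_P$ and $f_{P'}$ are averages of means over bands, so
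\begin{align}
|f_P-f_{P'}|\le C\big(G(P)+G(P')\big)+\sum_{(A,A')}|f_A-f_{A'}|. \label{recursion}
\end{align}
The cell $P$ has at most $2m$ tall children, each of relative area $1/(mM)$. By H\"older's inequality,
\begin{align*}
\sum_{A\subset P\text{ tall}}G(A)\le M^{-1}(2m)^{1/q'}(mM)^{1/q}G(P)\le2mM^{-1/q'}G(P).
\end{align*}
With \eqref{params}, this gives $\sum_{(A,A')}(G(A)+G(A'))\le\frac12(G(P)+G(P'))$. Now iterate \eqref{recursion}. After $j$ steps the remainder is $O((2m)^jr_{k+j}\LIP f)$, which tends to 0. Thus
\begin{align}
|f_P-f_{P'}|\lesssim G(P)+G(P'). \label{adjacent}
\end{align}

Applying \eqref{adjacent} within the columns of $P$, and comparing columns through a band, we get $|f_A-f_P|\lesssim G(P)$ for every child $A$ of $P$. Summing the martingale differences over all finer levels gives $(|f-f_P|)_P\lesssim G(P)$. If $P$ and $P'$ lie side by side, then \eqref{adjacent} also holds: compare the means over the heights common to both by horizontal integration, and use the last estimate. By (i) and (ii), every ball is covered by a bounded connected chain of cells of comparable size, contained in a bounded dilate of the ball. This gives \eqref{PI}.
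\end{proof}

\subsection{Markov convexity}
For $y=(x,z)$ and $y'=(x',z')$, let $\sigma(y,y')=d((x',z),(x',z'))$. This is the distance by which $y'$ has left the horizontal line through $y$.

\begin{lemma}\label{pathwise}
For every sequence $\{y_t\}_{t\in\Z}$ in $X$,
\begin{align*}
\sum_{i\ge0}\sum_{t}2^{-ip}\sigma(y_{t-2^i},y_t)^p\lesssim\sum_td(y_{t-1},y_t)^p.
\end{align*}
\end{lemma}

\begin{proof}
We may assume that the sequence is constant outside a finite interval. Take $K$ large, and join $y_{t-1}$ to $y_t$ by a path of length $\lambda_t\le2d(y_{t-1},y_t)$ with respect to $|\cdot|_K$. Parametrize the concatenation $\gamma$ by this length. Let $g$ equal $\lambda_t^{(p-1)/2}$ on the $t$-th part of the parameter interval and 0 outside it. Then $\int g^2=\sum_t\lambda_t^p$.

Consider a window $(t-2^i,t]$ whose subpath has length $\lambda>0$. Assign to it a dyadic interval $I\subset\R$ such that $|I|/2<\lambda\le|I|$ and the subpath is parametrized within $3I$. If $|I|\le\frac14$, choose $k=k(I)$ with $r_{k+1}<4|I|\le r_k$. For $K$ large, $k\le K$ for all windows. Put
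\begin{align*}
\theta(I)=\sum_{j=k(I)}^K2^{k(I)-j}\tau_j(\gamma|_{3I})\quad\text{if }|I|\le\tfrac14,\qquad\theta(I)=|I|^{1-p}\quad\text{otherwise}.
\end{align*}
We claim that
\begin{align}
\sigma(y_{t-2^i},y_t)^p\lesssim|I|^{p-1}\theta(I). \label{window}
\end{align}
This is clear if $|I|>\frac14$, since $X$ is bounded. Otherwise, apply Lemma \ref{climb} to the subpath, with the level $k$ node nearest to its starting point. We get $W\lesssim\min\{1,\theta(I)/|I|\}$ and $\Psi\lesssim W^{1/\kappa}$. For every $j\ge0$, the vertical segment defining $\sigma$ is covered by at most $2+T\Psi M^{\beta j}$ cells of level $k+j$. Choosing the best $j$ and using (i) gives $\sigma\lesssim r_k\Psi^{1/\beta}$. As $\kappa\beta\le p$, we obtain $\sigma^p\lesssim r_k^pW$, which proves \eqref{window}.

For each length, the intervals $3I$ split into three non-overlapping families. Only boundedly many lengths share a value of $k(I)$. So Lemma \ref{turns} gives the Carleson condition $\sum_{I\subset I_0}\theta(I)\lesssim|I_0|$ for all dyadic $I_0$.

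At most $6\cdot2^i$ windows of duration $2^i$ are assigned to a given $I$, because windows with the same $t$ modulo $2^i$ do not overlap. For each such window, $\lambda/2^i$ is at most the harmonic mean, over its parameter interval, of the function that equals $\lambda_t$ on the $t$-th part. Hence $(|I|/2^i)^{(p-1)/2}\lesssim g_{3I}$. Summing a geometric series in $i$, we find that the windows assigned to $I$ contribute
\begin{align*}
\lesssim\theta(I)\sum_i2^{i(1-p)}|I|^{p-1}\lesssim\theta(I)\,(g_{3I})^2.
\end{align*}
By the Carleson embedding theorem, $\sum_I\theta(I)(g_{3I})^2\lesssim\int g^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $Z$ be the image in $X$ of a Markov chain, and let $s<t$. Then
\begin{align*}
d(Z_t,\tilde Z_t(s))\le\sigma(Z_s,Z_t)+\sigma(Z_s,\tilde Z_t(s))+|x(Z_t)-x(\tilde Z_t(s))|.
\end{align*}
In \eqref{markov}, the first two terms are controlled by Lemma \ref{pathwise}. The last is controlled by the Markov $p$-convexity of $\R$, which holds for $p\ge2$ \cite{LNP,MN}. So $X$ is Markov $p$-convex.

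Suppose that a tangent of $X$ is biLipschitz to $\R^n$. A level $k$ cell contains at least $M^{\beta j}$ cells of level $k+j$, and $\beta>1$. By (i) and (ii), this forces $n\ge2$. The rescalings of $x$ subconverge to a Lipschitz function on the tangent. By Rademacher's theorem and $n\ge2$, there are segments in $\R^n$ along which this function oscillates by an arbitrarily small fraction of their length. We approximate fine chains along such segments in $X$. For every $\delta>0$, this gives a small $D>0$ and, for large $K$, a path $\gamma$ such that $|\gamma|_K\lesssim D$, the endpoints of $\gamma$ are at distance $D$, and $x$ oscillates by less than $\delta D$ along $\gamma$. The implicit constant does not depend on $\delta$.

Choose $k$ with $r_{k+1}<4\delta D\le r_k$. Lemma \ref{climb} gives $\Psi\lesssim1/\delta$. On the other hand, the endpoints have $\sigma\ge D/2$ when $\delta\le\frac12$. By (i), the corresponding vertical segment crosses a whole cell of some level $k_0$ with $r_{k_0}\approx D$. Every column of a cell contains at least $(m-1)T/4\ge2M$ children. So the segment crosses at least $(2M)^{k-k_0}$ cells of level $k$, and
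\begin{align*}
\Psi\ge T^{-1}(2M)^{k-k_0}\gtrsim2^{k-k_0}/\delta.
\end{align*}
As $k-k_0\to\infty$ when $\delta\to0$, this is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANN} A. Andoni, A. Naor, and O. Neiman, \emph{Snowflake universality of Wasserstein spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 657--700.

\bibitem{cheeger} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. \textbf{9} (1999), 428--517.

\bibitem{CK} J. Cheeger and B. Kleiner, \emph{Differentiability of Lipschitz maps from metric measure spaces to Banach spaces with the Radon--Nikod\'ym property}, Geom. Funct. Anal. \textbf{19} (2009), 1017--1028.

\bibitem{CKS} J. Cheeger, B. Kleiner, and A. Schioppa, \emph{Infinitesimal structure of differentiability spaces, and metric differentiation}, Anal. Geom. Metr. Spaces \textbf{4} (2016), 104--159.

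\bibitem{furstenberg} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 405--422.

\bibitem{gartland} C. Gartland, \emph{Estimates on the Markov convexity of Carnot groups and quantitative nonembeddability}, J. Funct. Anal. \textbf{279} (2020), 108697.

\bibitem{GMR} N. Gigli, A. Mondino, and T. Rajala, \emph{Euclidean spaces as weak tangents of infinitesimally Hilbertian metric measure spaces with Ricci curvature bounded below}, J. Reine Angew. Math. \textbf{705} (2015), 233--244.

\bibitem{HK} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. \textbf{181} (1998), 1--61.

\bibitem{keith} S. Keith, \emph{Modulus and the Poincar\'e inequality on metric measure spaces}, Math. Z. \textbf{245} (2003), 255--292.

\bibitem{KS} B. Kleiner and A. Schioppa, \emph{PI spaces with analytic dimension 1 and arbitrary topological dimension}, Indiana Univ. Math. J. \textbf{66} (2017), 495--546.

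\bibitem{laakso} T. J. Laakso, \emph{Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality}, Geom. Funct. Anal. \textbf{10} (2000), 111--123.

\bibitem{ledonne} E. Le Donne, \emph{Metric spaces with unique tangents}, Ann. Acad. Sci. Fenn. Math. \textbf{36} (2011), 683--694.

\bibitem{LNP} J. R. Lee, A. Naor, and Y. Peres, \emph{Trees and Markov convexity}, Geom. Funct. Anal. \textbf{18} (2009), 1609--1659.

\bibitem{li} S. Li, \emph{Markov convexity and nonembeddability of the Heisenberg group}, Ann. Inst. Fourier \textbf{66} (2016), 1615--1651.

\bibitem{MN} M. Mendel and A. Naor, \emph{Markov convexity and local rigidity of distorted metrics}, J. Eur. Math. Soc. \textbf{15} (2013), 287--337.

\bibitem{ostrovskii} M. I. Ostrovskii, \emph{Metric spaces nonembeddable into Banach spaces with the Radon--Nikod\'ym property and thick families of geodesics}, Fund. Math. \textbf{227} (2014), 85--96.

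\bibitem{pauls} S. D. Pauls, \emph{The large scale geometry of nilpotent Lie groups}, Comm. Anal. Geom. \textbf{9} (2001), 951--982.

\bibitem{pisier} G. Pisier, \emph{Martingales with values in uniformly convex spaces}, Israel J. Math. \textbf{20} (1975), 326--350.

\bibitem{sturm} K.-T. Sturm, \emph{Metric spaces of lower bounded curvature}, Exposition. Math. \textbf{17} (1999), 35--47.

\bibitem{sturm2} K.-T. Sturm, \emph{On the geometry of metric measure spaces. I}, Acta Math. \textbf{196} (2006), 65--131.

\end{thebibliography}
\end{document}
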